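\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\parskip\smallskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincoro}[maintheorem]{Corollary}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bT}{\overline{T}}

\begin{document}
\title[Small ball probabilities in every dimension]{Small ball probabilities for geodesics in every dimension without integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the geodesic $\Gamma_n$ of length $n$ in last passage percolation on $\Z\times\R^d$ with a quadratic step cost and an arbitrary stationary Gaussian environment of finite range. Let $\sigma_n$ be its mean transversal fluctuation. For every $d\ge1$, uniformly in large $m\le n$, we prove that $\Gamma_n$ stays in the tube of radius $\sigma_m$ with probability $\exp(-\Theta(n/m))$, and that it leaves the tube of radius $(n/m)\sigma_m$ with probability $\exp(-\Theta(n/m))$. At a time in the bulk, it lies within $\delta\sigma_n$ of the axis with probability $\Theta(\delta^d)$. For exactly solvable planar models these are the known estimates with exponents $3/2$, $3$ and $1$. Our proofs use no exact formula, no planarity and no unproved hypothesis. They also show that in every dimension the small ball exponent is strictly below its Brownian value $2$.
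\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and statement of main results}

The small ball problem asks how likely a random path is to stay in a tube much thinner than its typical width. For Brownian motion and the Brownian bridge, a tube of relative width $\delta$ has probability $\exp(-\Theta(\delta^{-2}))$ \cite{Chu}. Basu and Bhatia \cite{BB} showed that for the geodesic in exponential last passage percolation (LPP) on $\Z^2$ the answer is $\exp(-\Theta(\delta^{-3/2}))$. Both results fit one principle: if the tube is as wide as the typical fluctuation of a path of length $m$, then confinement costs a constant factor for every $m$ steps. This principle mentions neither the dimension nor exact solvability. We prove it for a class of LPP models in every dimension.

Fix $d\ge1$. Let $\{\eta_k\}_{k\in\Z}$ be i.i.d.\ centered stationary Gaussian fields on $\R^d$ with continuous sample paths. We assume only that their covariance $R$ satisfies
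\[
R(0)>0,\qquad R(x)=0\quad\text{for }|x|\ge1 .
\]
A path between integer times $s<t$ is a sequence $\gamma=(\gamma(s),\dots,\gamma(t))$ in $\R^d$. Its weight is
\[
H(\gamma):=\sum_{k=s+1}^{t}\Big(\eta_k(\gamma(k))-\tfrac12|\gamma(k)-\gamma(k-1)|^2\Big).
\]
The last passage time $T_{s,t}(x,y)$ is the largest weight of a path with $\gamma(s)=x$ and $\gamma(t)=y$, and a maximizing path is a geodesic. We write $T_n=T_{0,n}(0,0)$ and denote its almost surely unique geodesic by $\Gamma_n$. Set
\[
\|\gamma\|:=\max_k|\gamma(k)|,\qquad \sigma_n:=\E\|\Gamma_n\| .
\]
Unless stated otherwise, the positive constants $c,C,m_0$ depend only on $d$ and $R$. Our first main result is the small ball estimate.

\begin{maintheorem}\label{t:sb}
For all $n\ge m\ge m_0$,
\[
e^{-Cn/m}\le\P\big(\|\Gamma_n\|\le\sigma_m\big)\le Ce^{-cn/m}.
\]
The upper bound also holds for $\|\Gamma_n-f\|$, for every deterministic path $f$ with $f(0)=f(n)=0$.
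\end{maintheorem}

The second gives the small deviations of the one point distribution, with no lower limit on $\delta$.

\begin{maintheorem}\label{t:one}
For $\epsilon\in(0,\frac12)$ there are $c_\epsilon,C_\epsilon>0$ such that for all $n\ge m_0$, all integers $k\in[\epsilon n,(1-\epsilon)n]$ and all $\delta\in(0,1]$,
\[
c_\epsilon\delta^d\le\P\big(|\Gamma_n(k)|\le\delta\sigma_n\big)\le C_\epsilon\delta^d .
\]
\end{maintheorem}

The same method determines the opposite tail of the transversal fluctuation.

\begin{maintheorem}\label{t:ld}
For all $n\ge m\ge m_0$,
\[
e^{-Cn/m}\le\P\Big(\|\Gamma_n\|>\frac nm\,\sigma_m\Big)\le Ce^{-cn/m}.
\]
\end{maintheorem}

We shall also show that there is $\alpha=\alpha(d,R)<2$ with
\begin{equation}\label{e:sigreg}
c(n/m)^{1/\alpha}\le\sigma_n/\sigma_m\le C(n/m)^{3/4}\qquad(n\ge m\ge m_0).
\end{equation}
Thus Theorems \ref{t:sb} and \ref{t:ld} together cover all radii between a large constant and $cn$.

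It is predicted that $\sigma_n\asymp n^\xi$ for a wandering exponent $\xi=\xi(d)$. In that case the two theorems say that, for small $\delta$ and large $x$,
\[
\P(\|\Gamma_n\|\le\delta\sigma_n)=e^{-\Theta(\delta^{-1/\xi})},\qquad
\P(\|\Gamma_n\|>x\sigma_n)=e^{-\Theta(x^{1/(1-\xi)})}.
\]
The planar value $\xi=2/3$ gives the exponents $3/2$ and $3$. We neither assume nor prove that $\xi$ exists. Without it, we still obtain the following explicit bounds. Let $\pi_n$ be the linear interpolation of $k/n\mapsto\Gamma_n(k)/\sigma_n$.

\begin{maincoro}\label{c:lim}
With $\alpha<2$ as above, the following hold for $\delta\in(0,1)$.
\begin{enumerate}
\item[(i)] For $n\ge n_0(\delta)$,
\[
e^{-C\delta^{-\alpha}}\le\P\Big(\sup_{s\in[0,1]}|\pi_n(s)|\le\delta\Big)\le Ce^{-c\delta^{-4/3}}.
\]
\item[(ii)] The sequence $\pi_n$ is tight in $C([0,1],\R^d)$. Every subsequential limit $\pi$ satisfies the bounds in (i), and $\P(|\pi(s)|\le\delta)\asymp\delta^d$ uniformly for $s$ in compact subsets of $(0,1)$.
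\end{enumerate}
\end{maincoro}

\subsection{Background and related results}
For exponential LPP on $\Z^2$, the analogues of Theorems \ref{t:sb} and \ref{t:one} are the main results of \cite{BB}. For planar Poissonian LPP, the two-sided upper tail estimate with exponent $3$ is in \cite{HS}. Those proofs start from moderate deviation estimates that come from exact formulas. The one point estimate of \cite{BB} also relies on the planar ordering of geodesics. We know of no earlier two-sided small ball estimate for geodesics in a non-integrable model, or in any model with $d\ge2$.

Our model is the zero temperature directed polymer with Gaussian steps. It is also the variational problem for the Burgers equation with kick forcing, where shear invariance is a basic tool (see \cite{Bak}), and the case of curves in the harmonic minimal surface model of Dembin, Elboim, Hadas and Peled \cite{DEHP}. For smoothed white noise, they prove $cn^{1/2}\le\sigma_n\le Cn^{3/4}$, with lower bound $cn^{3/5}$ when $d=1$. They also compare passage time fluctuations with transversal fluctuations, up to a sum over scales that may cost a logarithmic factor. For first passage percolation, see \cite{NP,Cha} for conditional scaling relations and \cite{BSS,AB} for multiscale arguments in rotationally invariant models.

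Two known phenomena motivate our approach. First, the maximizer of Brownian motion minus a parabola has a log-concave density \cite{BW}. Second, in solvable models a geodesic conditioned to be very heavy resembles a Brownian bridge \cite{Liu,GHZ}. We also use a Gaussian convexity theorem of Chen \cite{Chen}, which Liu and Xie have applied to directed polymers; see \cite[Section 3]{B+}.

\subsection{Outline of the proofs and new contributions}
Shear invariance and Pr\'ekopa's theorem imply that the geodesic and the field values along it are jointly log-concave (Proposition \ref{p:lc}). We use this in three ways.

\subsubsection{Theorem \ref{t:sb}}
After the environment is tilted by $e^{\mu T_n}$, the geodesic is at least as likely to lie in a given symmetric convex set as a Gaussian bridge with step variance $1/\mu$. We choose $\mu$ so that undoing the tilt costs $e^{O(n/m)}$. The lower bound then follows from the Brownian small ball estimate. This replaces the barrier construction of \cite{BB}. For the upper bound we use independent time slabs, as in the alternative argument sketched in \cite[Section 3]{BB}. In place of planarity we compare two parallel tubes, a device familiar from work on scaling relations \cite{Cha,DEHP}.

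\subsubsection{The fluctuation scale}
To be sharp, both arguments need a single scale $\tau_n$ that controls passage times up to constant factors, uniformly in the endpoints, and that doubles whenever $n$ is multiplied by a fixed constant. This is Proposition \ref{p:reg}, the hardest step. It takes the place of the integrable input in \cite{BB}.

The idea is as follows. Suppose that $\tau_n$ is nearly constant over many scales. Then the cost of making chosen pieces of the geodesic heavy is nearly linear in the gain. By log-concavity, the weights of these pieces must then have large fluctuations at most of these scales. Parseval's identity shows that this is too much fluctuation in total.

\subsubsection{Theorems \ref{t:one} and \ref{t:ld}}
A log-concave density on $\R^d$ is controlled by its covariance. So Theorem \ref{t:one} reduces to a variance lower bound in each direction, which we obtain by shearing the environment along a tent function. The upper bound in Theorem \ref{t:ld} comes from the bridge comparison. For the lower bound we place a heavy tube away from the axis.

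\subsection*{Organization of the paper}
Section \ref{s:prelim} proves log-concavity and basic moment bounds. Section \ref{s:reg} proves the regularity of the fluctuation scale, and Section \ref{s:order} identifies the order of $\sigma_n$. Theorem \ref{t:sb} is proved in Section \ref{s:sb}, and the remaining results in Section \ref{s:one}. Section \ref{s:dis} lists open questions.

\section{Log-concavity, moment estimates and consequences}\label{s:prelim}

By Fernique's theorem and stationarity, $\sup_x(|\eta_k(x)|-\epsilon|x|^2)$ has all exponential moments for each $\epsilon>0$. Hence geodesics exist, and the supremum of $|T_{s,t}|$ over a compact set has all exponential moments.

By superadditivity, $g:=\lim\E T_n/n=\sup\E T_n/n$ exists. It is finite by Lemma \ref{l:mom} below. Put
\[
\bT_{s,t}(x,y):=T_{s,t}(x,y)-g(t-s),\qquad A_{s,t}(x,y):=\bT_{s,t}(x,y)+\frac{|y-x|^2}{2(t-s)},
\]
and let $\bT_n:=T_n-gn$ and $D_n:=-\E\bT_n\ge0$. The \emph{centered weight} of a path is its weight minus $g$ times its duration. Passage times over time intervals with disjoint interiors are independent.

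For a deterministic sequence $f$ in $\R^d$, the sheared environment $\eta^f_k:=\eta_k(\cdot+f(k))$ has the same law as $\eta$. Taking $f$ affine shows that $A_{s,t}$ is a stationary field on $\R^d\times\R^d$.

Let $\cP_n\cong\R^{d(n-1)}$ be the space of paths with $\gamma(0)=\gamma(n)=0$, and define
\[
\cE(\gamma,\gamma'):=\tfrac12\sum_{k=1}^n\langle\gamma(k)-\gamma(k-1),\gamma'(k)-\gamma'(k-1)\rangle,\qquad\cE(\gamma):=\cE(\gamma,\gamma).
\]
Writing $H^f$ for the weight in the environment $\eta^f$, we have for $\gamma,f\in\cP_n$
\begin{equation}\label{e:shear}
H^f(\gamma-f)=H(\gamma)+2\cE(\gamma,f)-\cE(f).
\end{equation}
The function $f\mapsto\max_\gamma(H(\gamma)+2\cE(\gamma,f))$ is convex. It is therefore differentiable almost everywhere, and at such points the maximizer is unique. By \eqref{e:shear}, the probability of uniqueness does not depend on $f$. So $\Gamma_n$ is almost surely unique, by Fubini's theorem (compare \cite{Pim}).

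\subsection{Inputs from convexity}
A measure $\nu$ is log-concave if $\nu(\lambda E+(1-\lambda)E')\ge\nu(E)^\lambda\nu(E')^{1-\lambda}$ for compact $E,E'$ and $\lambda\in(0,1)$. If $\nu$ is also symmetric and $\cC$ is symmetric and convex, this gives Anderson's inequality $\nu(\cC+x)\le\nu(\cC)$. We use the following known facts.

\begin{enumerate}
\item[(F1)] (Pr\'ekopa \cite{Pre}, Borell \cite{Bor1,Bor2}.) A locally finite measure on $\R^N$ is log-concave if and only if it has a log-concave density on an affine subspace. Linear images of log-concave measures, and weak limits of log-concave probability measures, are log-concave. Gaussian measures on separable Fr\'echet spaces are log-concave. Consequently, if $\zeta$ is Gaussian and $F(x,\zeta)$ is Borel and jointly log-concave, then $\E F(x,\zeta)=\int e^r\,\P(F(x,\zeta)>e^r)\,dr$ is log-concave in $x$.
\item[(F2)] (Royen \cite{Roy}.) Under a centered Gaussian measure on $\R^N$, any two symmetric convex sets are nonnegatively correlated.
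\item[(F3)] (Chen \cite{Chen}.) If $X$ is a convex function of a Gaussian vector and has all exponential moments, then $\mu\mapsto\mu^{-1}\log\E e^{\mu X}$, with value $\E X$ at $0$, is convex on $\R$.
\item[(F4)] (\cite[Theorem 5.14]{LV}.) A centered log-concave vector in $\R^d$ with identity covariance has a density that is at most $C$ everywhere and at least $c$ on the ball of radius $1/9$.
\end{enumerate}
Fact (F3) applies to $T_n$, which is an increasing limit of maxima over finitely many paths.

\subsection{Log-concavity of the geodesic}

\begin{proposition}\label{p:lc}
Let $V_k=\eta_k(\Gamma_n(k))$ for $1\le k\le n$. The law of $(\Gamma_n,V)$ on $\cP_n\times\R^n$ is log-concave and invariant under $(\gamma,v)\mapsto(-\gamma,v)$.
\end{proposition}

\begin{proof}
The symmetry holds because $\eta_k(-\,\cdot)$ has the law of $\eta_k$. For $\beta>0$, given the environment, sample $\gamma^\beta\in\cP_n$ with density proportional to $e^{\beta H}$. At a path $\gamma$ this density equals $1/\mathcal Z(\gamma,\eta^\gamma)$, where
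\[
\mathcal Z(\gamma,\zeta):=\int_{\cP_n}\exp\Big(\beta\Big[\sum_{k=1}^n\big(\zeta_k(f(k))-\zeta_k(0)\big)-\cE(f)-2\cE(f,\gamma)\Big]\Big)df .
\]
The exponent is affine in $(\gamma,\zeta)$. By H\"older's inequality, $1/\mathcal Z$ is jointly log-concave.

Write $\eta_k=\eta_k(0)R/R(0)+\eta_k^\perp$, where $\eta_k^\perp$ is Gaussian and independent of $\eta_k(0)$. For each fixed $\gamma$, the environment $\eta^\gamma$ has the law of $\eta$, and $\eta^\gamma_k(0)=\eta_k(\gamma(k))$. By Fubini's theorem, the pair $\big(\gamma^\beta,(\eta_k(\gamma^\beta(k)))_k\big)$ therefore has density
\[
(\gamma,v)\mapsto\varphi(v)\,\E\Big[1/\mathcal Z\big(\gamma,(v_kR/R(0)+\eta_k^\perp)_k\big)\Big],
\]
where $\varphi$ is the Gaussian density of $(\eta_k(0))_k$. This is log-concave by (F1). As $\beta\to\infty$, the pair converges in probability to $(\Gamma_n,V)$, since $H$ is continuous, decays quadratically and has a unique maximizer. Apply (F1) again.
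\end{proof}

The weight of each step of $\Gamma_n$ is a concave function of $(\Gamma_n,V)$. Suppose that each of $W_1,\dots,W_K$ is a constant plus a nonnegative combination of these step weights. Then Proposition \ref{p:lc} shows that
\begin{equation}\label{e:surv}
u\mapsto\P(W_1\ge u_1,\dots,W_K\ge u_K)\quad\text{is log-concave on }\R^K.
\end{equation}
In particular, $u\mapsto\P(T_n\ge u)$ is log-concave.

Let $G_n(\mu):=\log\E e^{\mu\bT_n}$. Let $B_n\in\cP_n$ be the standard Gaussian bridge, whose density is proportional to $e^{-\cE}$. It is a Brownian bridge sampled at integer times, so for all $r>0$
\begin{equation}\label{e:bridge}
\P(\|B_n\|\le r)\ge ce^{-Cn/r^2},\qquad\P(\|B_n\|>r)\le Ce^{-cr^2/n}.
\end{equation}

\begin{lemma}\label{l:tilt}
Let $\mu>0$, let $\cC\subset\cP_n$ be closed, symmetric and convex, and put $p=\P(\mu^{-1/2}B_n\in\cC)$. Then
\begin{equation}\label{e:tilt}
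\E\big[e^{\mu\bT_n};\Gamma_n\in\cC\big]\ge p\,e^{G_n(\mu)}.
\end{equation}
Consequently,
\begin{equation}\label{e:untilt}
\P(\Gamma_n\in\cC)\ge p^2e^{2G_n(\mu)-G_n(2\mu)},\qquad
\P(\Gamma_n\notin\cC)^2\le(1-p)\,e^{G_n(\mu)+G_n(-\mu)}.
\end{equation}
\end{lemma}

\begin{proof}
We have $T_n=\sum V_k-\cE(\Gamma_n)$. The measure $\E[e^{\mu\sum V_k};\Gamma_n\in\cdot\,]$ is thus locally finite. It is symmetric and log-concave by Proposition \ref{p:lc}, so it has an even log-concave density $F$ on a linear subspace.

Let $\nu$ be the Gaussian probability measure on that subspace with density proportional to $e^{-\mu\cE}$. Under the tilt $e^{\mu T_n}$, the law of $\Gamma_n$ is $F\,d\nu/\int F\,d\nu$. Applying (F2) to $\cC$ and the level sets of $F$ shows that this law gives $\cC$ mass at least $\nu(\cC)$. The law of $\mu^{-1/2}B_n$ is the convolution of $\nu$ with another Gaussian measure, so $\nu(\cC)\ge p$ by Anderson's inequality. This proves \eqref{e:tilt}. Both parts of \eqref{e:untilt} follow from the Cauchy--Schwarz inequality.
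\end{proof}

\subsection{Exponential moments and the fluctuation scale}
For $\mu\ge0$, the sequence $G_n(\mu)$ is superadditive. Let
\[
\Lambda(\mu):=\lim_nG_n(\mu)/n=\sup_nG_n(\mu)/n .
\]
Jensen's inequality gives $\Lambda\ge0$. The next lemma is an approximate converse to $G_n\le n\Lambda$. Its first inequality is a zero temperature form of the fractional moment method (see \cite{CV}).

\begin{lemma}\label{l:mom}
The quantities $g$ and $\Lambda(\mu)$ are finite. Let $\mu>0$ and $1\le\ell\le t$. Let $Q$ be the cube of side $\sqrt{\ell/\mu}$ centered at $0$, and put $A^*=\sup_{x,y\in Q}A_{0,t}(x,y)$. Then
\begin{equation}\label{e:cube}
t\Lambda(\mu)-C\log(2t/\ell)\le\log\E e^{\mu A^*}\le G_{t+2\ell}(\mu)+2\mu D_\ell+C.
\end{equation}
In particular, for $n\ge3\ell$,
\begin{equation}\label{e:Glow}
G_n(\mu)\ge\tfrac n3\Lambda(\mu)-2\mu D_\ell-C\log(n/\ell).
\end{equation}
\end{lemma}

\begin{proof}
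Tile $\R^d$ by translates of $Q$. If $x,y$ lie in the cubes centered at $z,z'$, then $|x-y|^2\ge\frac12|z-z'|^2-d\ell/\mu$. Sum over the cubes that a path visits at times $t,2t,\dots,jt$. By independence and stationarity,
\[
\E e^{\mu\bT_{jt}}\le\Big(\E e^{\mu A^*}\sum_{z\in\Z^d}e^{d/2-\ell|z|^2/(4t)}\Big)^j\le\Big(C(t/\ell)^{d/2}\,\E e^{\mu A^*}\Big)^j .
\]
This computation is valid with any constant in place of $g$. Using the constant $0$ and $t=\ell=1$, in which case $A_{0,1}(x,y)=\eta_1(y)$, we see that $g$ and $\Lambda$ are finite. Letting $j\to\infty$ gives the first inequality in \eqref{e:cube}.

For the second, note that for $x,y\in Q$,
\[
\bT_{-\ell,t+\ell}(0,0)\ge A_{-\ell,0}(0,x)+A_{0,t}(x,y)+A_{t,t+\ell}(y,0)-C/\mu .
\]
Condition on $\eta_1,\dots,\eta_t$ and choose $x,y$ attaining $A^*$. The first and third terms have conditional mean $-D_\ell$. Jensen's inequality completes the proof.
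\end{proof}

Applying (F3) at the points $-\mu,\mu,2\mu$ gives
\begin{equation}\label{e:neg}
G_n(-\mu)\le G_n(2\mu)-3G_n(\mu)\qquad(\mu>0).
\end{equation}
Fact (F3) also shows that $\mu^{-2}\log\E e^{\mu(T_n-\E T_n)}$ is nondecreasing on $(0,\infty)$. Hence so is $\Lambda(\mu)/\mu^2$. Moreover $\Lambda$ is convex, and $\Lambda(\mu)\ge G_1(\mu)\to\infty$ as $\mu\to\infty$. So there is a unique $\mu_n>0$ with
\[
\Lambda(\mu_n)=1/n .
\]
We define the \emph{fluctuation scale} $\tau_n:=1/\mu_n$. The monotonicity of $\Lambda(\mu)/\mu^2$ gives, for $m\le n$ and $\lambda\ge1$,
\begin{equation}\label{e:tau}
\tau_m\le\tau_n\le(n/m)^{1/2}\tau_m,\qquad\Lambda(\lambda\mu_m)\ge\lambda^2/m .
\end{equation}

\section{Regularity of the fluctuation scale}\label{s:reg}

To control passage times uniformly in their endpoints, set
\[
M_{s,t}:=\sup_{x,y\in\R^d}\Big(|A_{s,t}(x,y)|-\frac{|x|^2+|y|^2}{4(t-s)}\Big),\qquad M_{t,t}:=0 .
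\]
By stationarity and summation over unit cubes, $M_{s,t}$ has all exponential moments. Let $b_n$ be the least $b$ such that $\E e^{M_{0,t}/b}\le2$ for all $t\le n$. Then $D_t\le\E|\bT_t|\le b_n$ for $t\le n$.

For $b\ge b_t$ and $\rho>0$, cover the ball of radius $\rho$ by balls of radius $\sqrt{tb}$. Stationarity and Jensen's inequality give
\begin{equation}\label{e:window}
\E\sup_{|x|,|y|\le\rho}|A_{0,t}(x,y)|\le Cb\log\Big(2+\frac{\rho^2}{tb}\Big).
\end{equation}

\begin{proposition}\label{p:reg}
There is $\kappa>0$ such that for all $n\ge m\ge1$,
\[
b_n\le C\tau_n\qquad\text{and}\qquad\tau_n\ge c(n/m)^\kappa\tau_m .
\]
\end{proposition}

The two assertions are proved together, using the following lemmas. The first bounds $b_n/\tau_n$ when $\tau$ grows quickly. The second shows that $\tau$ grows quickly when $b_n/\tau_n$ is bounded.

\begin{lemma}\label{l:B}
For $1\le\ell\le n$, we have $b_n\le C(\tau_n+b_\ell)\log(2n/\ell)$.
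\end{lemma}

\begin{lemma}\label{l:A}
There is a constant $a_0$ with the following property. Let $a\ge a_0$, and suppose that $b_n\le a\tau_n$ and $\log(n/\ell)\ge a^{3/4}$. Then $\tau_n\ge2\tau_\ell$.
\end{lemma}

What matters in Lemma \ref{l:A} is that the exponent $3/4$ is less than $1$.

\begin{proof}[Proof of Proposition \ref{p:reg}]
Suppose that $a:=b_n/\tau_n\ge a_0$ and that $b_t/\tau_t\le a$ for all $t\le n$. For the first assertion it suffices to bound every such $a$ by a constant. Let
\[
r=\lceil e^{a^{3/4}}\rceil,\qquad p=\lceil\log_2a\rceil,\qquad\ell=\max(1,\lfloor n/r^p\rfloor).
\]
If $n\ge r^p$, then $p$ applications of Lemma \ref{l:A} give $\tau_n\ge a\tau_\ell\ge b_\ell$. Otherwise $\ell=1$ and $b_1\le C\tau_1\le C\tau_n$. In both cases $n/\ell\le2r^p$, so Lemma \ref{l:B} gives $a\le Ca^{3/4}\log a$. Thus $a\le C$.

Lemma \ref{l:A} now applies with a fixed $a$ at all scales. It gives an integer $r$ with $\tau_{rn}\ge2\tau_n$ for every $n$, and the second assertion follows.
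\end{proof}

\subsection{Proof of Lemma \ref{l:B}}
Put $J=\log(2n/\ell)$ and $\mu=\frac12(\tau_n+b_\ell)^{-1}$. By Jensen's inequality, it suffices to show that $\E e^{\mu M_{0,t}}\le e^{CJ}$ for $t\le n$. This is clear if $t\le\max(\ell,5)$.

For larger $t$, let $k=\min(\ell,\lfloor t/5\rfloor)\ge\ell/10$ and $s=t-2k\ge3k$. Since $2\mu\le\mu_n$, we have $G_s(2\mu)\le1$. By \eqref{e:Glow} and $\mu D_k\le1$, we have $G_s(\mu)\ge-CJ$. Hence \eqref{e:neg} gives $G_s(-\mu)\le CJ$.

Let $Q$ be the cube of side $\sqrt{k/\mu}$ centered at $0$. For $x,y\in Q$, forcing the path through $0$ at times $k$ and $t-k$ gives
\[
A_{0,t}(x,y)\ge\bT_{k,t-k}(0,0)-M_{0,k}-M_{t-k,t}-C/\mu .
\]
The three random terms are independent, so $\E\exp(\mu\sup_{Q\times Q}(-A_{0,t}))\le e^{CJ}$. By \eqref{e:cube}, we also have $\E\exp(\mu\sup_{Q\times Q}A_{0,t})\le C$. By stationarity, both bounds hold for any pair of translates of $Q$. Summing over the pairs in a tiling, with the weights $e^{-\mu(|x|^2+|y|^2)/(4t)}$, costs a factor $C(t/k)^d\le e^{CJ}$. \qed

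\subsection{Proof of Lemma \ref{l:A}}
Assume for contradiction that $\tau_n<2\tau_\ell$. Throughout the proof, $a$ is large and the constants $c,C$ do not depend on it.

\subsubsection{Choice of parameters}
Set
\[
\tau=\tau_\ell,\quad b=2a\tau,\quad h=a^2\tau,\quad N=\lceil a^{0.7}\rceil,\quad q=\lceil a^3\rceil,\quad t_j=\ell q^j,\quad L=2t_{N+1}.
\]
Then $\log(L/\ell)\le a^{3/4}$, so $L\le n$. Also $b_n\le b$, and $\mu_t\in[1/(2\tau),1/\tau]$ for $\ell\le t\le n$.

Let $S_k$ be the centered weight of $\Gamma_L$ up to time $k$. We have $S_k\le M_{0,k}$, $S_L-S_k\le M_{k,L}$ and $S_L\ge-M_{0,L}$. Therefore
\begin{equation}\label{e:S2}
\E S_k^2\le Cb^2\qquad(0\le k\le L).
\end{equation}
Divide $\{1,\dots,L\}$ into consecutive blocks of length $t_j$, and let $S^{(j)}_k$ be the average of $S$ over the block containing $k$. These partitions are nested. By orthogonality and \eqref{e:S2}, the numbers
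\[
e_j:=\frac1L\sum_{k=1}^L\E\big(S^{(j)}_k-S^{(j+1)}_k\big)^2
\]
satisfy $\sum_{j=1}^Ne_j\le Cb^2$. In addition, $\sum_{j=1}^N(\mu_{t_{j-1}}-\mu_{t_j})\le1/(2\tau)$. So we can fix $j\in\{1,\dots,N\}$ such that, writing $t=t_j$, $\mu=\mu_{t_j}$ and $\mu'=\mu_{t_{j-1}}$,
\begin{equation}\label{e:goodj}
e_j\le\frac{Cb^2}N,\qquad0\le\mu'-\mu\le\frac2{N\tau},\qquad t\Lambda(\mu)=1,\qquad t\Lambda(\mu')=q .
\end{equation}

Let $K=L/(2t)$, so that $q\le K\le e^{a^{3/4}}$, and call the blocks of length $t$ in order $I_1,\dots,I_{2K}$. For $2\le i\le K$, let $\widehat S_i$ be the average of $S$ over $I_{2i-1}$. Put $\widehat S_1=0$ and $\widehat S_{K+1}=S_L$. Define
\[
W_i:=\widehat S_{i+1}-\widehat S_i\quad(1\le i\le K),\qquad
\Psi(u):=e^{\mu\sum u_i}\,\P(W_i\ge u_i\text{ for all }i).
\]
Each $W_i$ is a nonnegative combination of centered step weights, and $\sum W_i=\bT_L$. So $\Psi$ is log-concave by \eqref{e:surv}, and
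\begin{equation}\label{e:mass}
\int_{\R^K}\Psi=\mu^{-K}e^{G_L(\mu)}\le(2e^2\tau)^K .
\end{equation}
We shall find a point at which $\Psi$ is large, and a large set on which $\Psi$ is not too small. Interpolating between them will contradict \eqref{e:mass}.

\subsubsection{A point at which $\Psi$ is large}
Suppose that $1<i<K$ and that $I_{2i-1}$ and $I_{2i+1}$ lie in the same block of length $t_{j+1}$. Then $W_i$ is the difference of the values of $S^{(j)}-S^{(j+1)}$ on these two blocks. There are at most $2K/q+2$ other indices, and for these we use \eqref{e:S2}. Hence
\[
\frac1K\sum_i\E W_i^2\le8e_j+\frac{Cb^2}q\le v^2,\qquad\text{where }v:=\frac{Ca\tau}{\sqrt N}\ge\tau .
\]
With probability at least $1/2$, we have both $\sum W_i^2\le4Kv^2$ and $\sum W_i\ge-4b$. The Euclidean ball of radius $2v\sqrt K$ meets at most $(Cv/\tau)^K$ cubes of the grid $\tau\Z^K$. Choose the cube that most likely contains $W$ on this event, and let $u^0$ be its lowest corner. Then $\mu\sum u_i^0\ge-8a-K\ge-9K$. So, for some $c<1$,
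\begin{equation}\label{e:peak}
\Psi(u^0)\ge(c\tau/v)^K .
\end{equation}

\subsubsection{Prescribing the weight of one block}
Let $\rho^2=a^3KLb$ and $\mathcal W=\{\|\Gamma_L\|\le\rho\}$. By \eqref{e:untilt} with parameter $1/b$, together with \eqref{e:bridge},
\begin{equation}\label{e:W}
\P(\mathcal W^c)\le Ce^{-ca^3K}.
\end{equation}
To the even block $I_{2i}$ we attach the variables
\[
Y_i:=A_{(2i-1)t,2it}(0,0),\qquad X_i:=\sup_{|x|,|y|\le\rho}A_{(2i-1)t,2it}(x,y)\ge Y_i .
\]
The ball of radius $\rho$ is covered by $e^{Ca}$ cubes of side $\sqrt{t/\mu}$. So \eqref{e:cube}, with both lengths equal to $t$, gives
\begin{equation}\label{e:Xup}
\P(X_i\ge u)\le e^{Ca-\mu u}\qquad(u\in\R).
\end{equation}
We claim the nearly matching lower bound
\begin{equation}\label{e:Ylow}
\P(Y_i\ge y)\ge e^{-\mu y-3a^2}\qquad(0\le y\le Nh).
\end{equation}

To see this, let $\psi(u)=\mu'u+\log\P(Y_i\ge u)$, which is concave by \eqref{e:surv}. Since $\P(Y_i\ge-2b)\ge1/2$, we have $-4a-1\le\psi(-2b)\le0$. Suppose that $\psi(y)<\psi(-2b)-1$ for some $y\in[0,Nh]$. Concavity then gives $\psi(u)\le-(u+2b)/(y+2b)$ for $u\ge y$. On $[0,y]$ we have $\psi\le Ca+2a^2$, by \eqref{e:Xup} and \eqref{e:goodj}. For $u\le0$ we have $\psi(u)\le\mu'u$. It follows that
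\[
e^{G_t(\mu')}=\mu'\int_\R e^{\psi}\le e^{Ca^2}.
\]
But \eqref{e:Glow}, with $\lfloor t/3\rfloor$ as the shorter length, gives $G_t(\mu')\ge q/3-Ca$. This is a contradiction, since $q\ge a^3$. Thus $\psi\ge-4a-2$ on $[0,Nh]$. As $(\mu'-\mu)Nh\le2a^2$, this proves \eqref{e:Ylow}.

Since $\mu h\ge a^2/2$, the bounds \eqref{e:Xup} and \eqref{e:Ylow} imply
\begin{equation}\label{e:plant}
\P(y\le Y_i\le X_i\le y+10h)\ge\tfrac12e^{-\mu y-3a^2}\qquad(0\le y\le Nh).
\end{equation}

For the odd blocks, let $\Omega_{r,s}=\sup_{|x|,|y|\le\rho}|A_{r,s}(x,y)|$, with $\Omega_{s,s}=0$. If $I_{2i-1}=\{r+1,\dots,r+t\}$, put
\[
Z_i:=\Omega_{r,r+t}+\frac1t\sum_{k\in I_{2i-1}}(\Omega_{r,k}+\Omega_{k,r+t}),
\]
and let $Z_{K+1}=0$. By \eqref{e:window} and the bound $\frac1t\sum_{k\le t}\log(t/k)\le1$, we get $\E Z_i\le Cba^{3/4}\le h/2$. So $\P(Z_i\le h)\ge1/2$.

\subsubsection{A large set on which $\Psi$ is not too small}
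For $y\in\{h,2h,\dots,Nh\}^K$, let $\mathcal F_y$ be the event that $y_i\le Y_i\le X_i\le y_i+10h$ and $Z_i\le h$ for every $i$. Different blocks are independent. By \eqref{e:plant}, \eqref{e:W} and $N=o(a)$,
\[
\P(\mathcal F_y\cap\mathcal W)\ge\tfrac12\exp\Big(-\mu\sum y_i-4a^2K\Big).
\]
On $\mathcal W$, bounding each piece of the geodesic by the corresponding supremum gives $W_i\le Z_i+X_i+Z_{i+1}$. Forcing a path through $0$ at all multiples of $t$ gives $\sum W_i=\bT_L\ge\sum(Y_i-Z_i)$. So on $\mathcal F_y\cap\mathcal W$,
\[
W_i\le y_i+12h\quad\text{for all }i,\qquad\sum W_i\ge\sum y_i-Kh .
\]
Hence $h\lfloor W_i/h\rfloor=y_i+12h-k_ih$ for integers $k_i\ge0$ with $\sum k_i\le14K$. There are at most $2^{15K}$ such vectors $(k_i)$. Choose the most likely one on this event, and let $u(y)\in h\Z^K$ have coordinates $y_i+12h-k_ih$.

Every $u$ in the cube $u(y)-[0,h)^K$ satisfies $\sum u_i\ge\sum y_i-3Kh$. Since $\mu h\le a^2$, it follows that $\Psi(u)\ge e^{-8a^2K}$. The map $y\mapsto u(y)$ is at most $2^{15K}$ to one, and distinct values give disjoint cubes. Therefore
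\begin{equation}\label{e:vol}
\operatorname{vol}\{\Psi\ge e^{-8a^2K}\}\ge(2^{-15}Nh)^K .
\end{equation}

\subsubsection{Conclusion}
Contract the set in \eqref{e:vol} towards $u^0$ by the factor $a^{-2}$. The image has volume at least $(2^{-15}N\tau)^K$. By log-concavity and \eqref{e:peak}, we have $\Psi\ge e^{-8K}(c\tau/v)^K$ on the image. Comparing with \eqref{e:mass} and taking $K$th roots gives
\[
N\le Cv/\tau\le Ca/\sqrt N .
\]
Thus $N\le Ca^{2/3}$. For large $a$ this contradicts $N\ge a^{0.7}$. \qed

\section{The order of the transversal fluctuation}\label{s:order}

Let $w_n:=\sqrt{n\tau_n}$. In this section we show that $\sigma_n\asymp w_n$. We first remove the tilt from Lemma \ref{l:tilt}.

\begin{proposition}\label{p:comp}
For $1\le m\le n$ and every closed symmetric convex set $\cC\subset\cP_n$,
\begin{align}
\P(\Gamma_n\in\cC)&\ge e^{-Cn/m}\,\P(\sqrt{2\tau_m}\,B_n\in\cC)^2,\label{e:in}\\
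\P(\Gamma_n\notin\cC)&\le e^{Cn/m}\,\P(\sqrt{2\tau_m}\,B_n\notin\cC)^{1/2}.\label{e:out}
\end{align}
\end{proposition}

\begin{proof}
Take $\mu=\mu_m/2$. Then $G_n(2\mu)\le n/m$. By Jensen's inequality, Proposition \ref{p:reg} and \eqref{e:tau}, we have $G_n(\mu)\ge-\mu D_n\ge-Cn/m$. By \eqref{e:neg},
\[
G_n(\mu)+G_n(-\mu)\le G_n(2\mu)-2G_n(\mu)\le Cn/m .
\]
Now apply \eqref{e:untilt}.
\end{proof}

Taking $m=n$ in \eqref{e:out} gives
\begin{equation}\label{e:subg}
\P(\|\Gamma_n\|>xw_n)\le Ce^{-cx^2}\qquad(x>0).
\end{equation}
For a lower bound on $\sigma_n$, we show that $T_n$ cannot be well approximated by each of two independent variables. By \eqref{e:Glow} and Proposition \ref{p:reg}, for $n\ge3$ and $\mu>0$,
\begin{equation}\label{e:Glow2}
G_n(\mu)\ge\tfrac n3\Lambda(\mu)-C\mu\tau_n-C .
\end{equation}

\begin{lemma}\label{l:anti}
There is $\epsilon_0>0$ with the following property. Let $n\ge3$, let $T$ have the law of $\bT_n$, and let $U,U'$ be independent of each other. Then
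\[
\P\big(|T-U|+|T-U'|\le\epsilon_0\tau_n\big)\le0.9 .
\]
\end{lemma}

\begin{proof}
Suppose not, and put $\epsilon=2\epsilon_0\le1/6$. Then $\P(|U-U'|\le\epsilon_0\tau_n)>0.9$. By independence, there is a number $u$ with $\P(|U-u|\le\epsilon_0\tau_n)>0.9$. Hence $\P(|T-u|\le\epsilon\tau_n)>0.8$. Since $\E|T|\le C\tau_n$, this forces $|u|\le C\tau_n$.

The log-concave function $x\mapsto\P(T\ge x)$ exceeds $0.8$ at $u-\epsilon\tau_n$ and is below $0.2$ at $u+2\epsilon\tau_n$. Therefore
\[
\P(T\ge u+2\epsilon\tau_n+x)\le e^{-x/(3\epsilon\tau_n)}\qquad(x\ge0).
\]
For $\mu=\mu_n/(6\epsilon)$, this gives $G_n(\mu)\le C/\epsilon$. On the other hand, \eqref{e:Glow2} and \eqref{e:tau} give $G_n(\mu)\ge c/\epsilon^2-C/\epsilon$. These bounds are incompatible for small $\epsilon$.
\end{proof}

The next proof is our first use of the finite range of $R$.

\begin{proposition}\label{p:dir}
For $n\ge m_0$, $0<k<n$ and every unit vector $e\in\R^d$,
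\[
\E|\langle e,\Gamma_n(k)\rangle|\ge c\,\frac{\min(k,n-k)}n\,w_n .
\]
\end{proposition}

\begin{proof}
Let $f\in\cP_n$ be linear on $[0,k]$ and on $[k,n]$, with $f(k)=e$. Then $2\cE(\gamma,f)=p\langle e,\gamma(k)\rangle$, where $p=\frac1k+\frac1{n-k}$. Let $T^r$ and $\Gamma^r$ denote $\bT_n$ and $\Gamma_n$ in the environment $\eta^{rf}$. By \eqref{e:shear}, the function $r\mapsto T^r$ is convex up to a quadratic term, and its derivative is almost everywhere $p\langle e,\Gamma^r(k)\rangle$. Since $\Gamma^r$ has the law of $\Gamma_n$,
\begin{equation}\label{e:deriv}
\E|T^r-T^0|\le pr\,\E|\langle e,\Gamma_n(k)\rangle|\qquad(r>0).
\end{equation}

By \eqref{e:subg}, we can choose $\rho=Cw_n$ with $\P(\|\Gamma_n\|>\rho)\le0.01$. Let $\ell=\lfloor\lambda n\rfloor$ for a small constant $\lambda$. Replace $\eta_i$ by the constant $g$ for $i\le\ell$ and for $i>n-\ell$. In this modified environment, let $U$ be the largest centered weight of a path in $\cP_n$ with $\|\gamma\|\le\rho$. The optimal path is linear on the two end intervals. So on $\{\|\Gamma_n\|\le\rho\}$,
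\[
|T^0-U|\le\sup_{|x|\le\rho}|A_{0,\ell}(0,x)|+\sup_{|y|\le\rho}|A_{n-\ell,n}(y,0)| .
\]
By \eqref{e:window} and Proposition \ref{p:reg}, the right side has mean at most
\[
C\tau_\ell\log(n/\ell)\le C(\ell/n)^\kappa\log(n/\ell)\,\tau_n .
\]
Fix $\lambda$ small enough that $\P(|T^0-U|>\epsilon_0\tau_n/4)\le0.02$ for all $n\ge1/\lambda$.

Now take $r=(2\rho+1)n/\ell\le Cw_n$, and let $U'$ be defined as $U$ but from $\eta^{rf}$. For $\ell<i\le n-\ell$, we have $|rf(i)|\ge2\rho+1$. Thus $U$ and $U'$ are independent. The pair $(T^r,U')$ has the law of $(T^0,U)$. By Lemma \ref{l:anti},
\[
\P(|T^r-T^0|>\epsilon_0\tau_n/2)\ge0.1-0.04 .
\]
Then \eqref{e:deriv} gives $\E|\langle e,\Gamma_n(k)\rangle|\ge c\tau_n/(pw_n)=cw_n/(pn)$, as required.
\end{proof}

Combining \eqref{e:subg} with Proposition \ref{p:dir}, we obtain
\begin{equation}\label{e:sigma}
cw_n\le\sigma_n\le Cw_n\qquad(n\ge m_0).
\end{equation}
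With \eqref{e:tau} and Proposition \ref{p:reg}, this proves \eqref{e:sigreg} for $\alpha=2/(1+\kappa)$.

\section{Upper and lower bounds for the small ball probability}\label{s:sb}

\begin{proof}[Proof of Theorem \ref{t:sb}, upper bound]
By Proposition \ref{p:lc} and Anderson's inequality, it is enough to treat $f=0$. Let $r=\sigma_m$ and $t=\lambda m$, where $\lambda\ge5$ is an integer to be chosen. Fix $z\in\R^d$ with $|z|=2r+1$. Call $\{|x|\le r\}$ the first tube and $\{|x-z|\le r\}$ the second tube.

Let $\mathcal B$ be the event that some geodesic from time $0$ to time $t$, with any endpoints, lies in the first tube. Define $\mathcal B'$ in the same way for the second tube. These events have the same probability. We claim that $\P(\mathcal B)\le0.99$ if $\lambda$ is a large constant.

Let $U$ and $U'$ be the largest centered weights of paths from time $2m$ to time $t-2m$, with free endpoints, in the first and second tubes. They are independent, since the tubes are at distance $1$. Put $T=\bT_{m,t-m}(0,0)$ and
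\[
\Xi:=\sum_{s\in\{0,\,m,\,t-2m,\,t-m\}}\ \sup_{|x|,|y|\le3r+1}|\bT_{s,s+m}(x,y)| .
\]
Since $3r+1\le Cw_m$, Proposition \ref{p:reg} gives $\E\Xi\le C\tau_m$, with $C$ independent of $\lambda$.

Extending the paths that attain $U$ and $U'$ shows that $T\ge\max(U,U')-\Xi$. On $\mathcal B$, let $x,y$ be the endpoints of a geodesic in the first tube. Then
\[
T-\Xi\le\bT_{0,t}(x,y)\le U+\Xi .
\]
Thus $|T-U|\le2\Xi$ on $\mathcal B$. Likewise, $|T-U'|\le2\Xi$ on $\mathcal B'$. If $\P(\mathcal B)>0.99$, Markov's inequality shows that $|T-U|+|T-U'|\le C\tau_m$ with probability at least $0.97$. By Proposition \ref{p:reg}, we can fix $\lambda$ so that $C\tau_m\le\epsilon_0\tau_{t-2m}$ for all $m$. This contradicts Lemma \ref{l:anti} and proves the claim.

Every piece of a geodesic is a geodesic. So if $\|\Gamma_n\|\le r$, then the translate of $\mathcal B$ occurs in each of the $\lfloor n/t\rfloor$ consecutive time intervals of length $t$. These events are independent. Hence $\P(\|\Gamma_n\|\le r)\le0.99^{\lfloor n/t\rfloor}\le Ce^{-cn/m}$.
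\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sb}, lower bound]
By \eqref{e:sigma}, we have $\sigma_m\ge c\sqrt{m\tau_m}$. Apply \eqref{e:in} to $\cC=\{\|\gamma\|\le\sigma_m\}$, and then \eqref{e:bridge}. This gives
\[
\P(\|\Gamma_n\|\le\sigma_m)\ge e^{-Cn/m}\,\P(\|B_n\|\le c\sqrt m)^2\ge e^{-C'n/m}.\qedhere
\]
\end{proof}

\section{One point small deviation estimates and the upper tail}\label{s:one}

\begin{proof}[Proof of Theorem \ref{t:one}]
The vector $\Gamma_n(k)/\sigma_n$ is symmetric and log-concave by Proposition \ref{p:lc}. By \eqref{e:subg}, Proposition \ref{p:dir} and \eqref{e:sigma}, all eigenvalues of its covariance matrix lie in $[c\epsilon^2,C]$. By (F4), it has a density that is at most $C_\epsilon$ everywhere and at least $c_\epsilon$ on a ball of radius $c_\epsilon$ about $0$. Integrate over the ball of radius $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ld}]
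Write $K=n/m$ and $x=K\sigma_m$. By \eqref{e:sigma}, we have $x^2/n\asymp K\tau_m$.

For the upper bound, let $\lambda$ be a large integer. The bound is trivial if $K<\lambda$. Otherwise, apply \eqref{e:out} with $\lambda m$ in place of $m$. Since $\tau_{\lambda m}\le\sqrt\lambda\,\tau_m$, the bound \eqref{e:bridge} gives
\[
\P(\|\Gamma_n\|>x)\le C\exp\big(CK/\lambda-cK/\sqrt\lambda\big).
\]
This suffices once $\lambda$ is a large constant.

For the lower bound, let $\lambda$ again be large. In this part, dependence of constants on $\lambda$ is shown explicitly. Put $\mu=\lambda\mu_m$, $t=\lfloor n/3\rfloor$ and $n'=n-2t$. Fix $z$ with $|z|=x+w_n+1$, so that $|z|^2/t\le CK\tau_m$. Let $U$ be the largest centered weight of a path from $z$ at time $t$ to $z$ at time $n-t$ that stays within distance $w_n$ of $z$.

Since $\mu w_n^2\ge n$, the bounds \eqref{e:tilt}, \eqref{e:bridge}, \eqref{e:Glow2} and \eqref{e:tau} give, for large $\lambda$,
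\[
\E e^{\mu U}\ge c\,e^{G_{n'}(\mu)}\ge c\exp(\lambda^2K/9-C\lambda K)\ge2\exp(\lambda^2K/10).
\]
If $m\ge m_0(\lambda)$, Proposition \ref{p:reg} provides an integer $j\ge m/C_\lambda$ with $2\mu\le\mu_j$. So $\E e^{2\mu U}\le e^{n\Lambda(2\mu)}\le e^{C_\lambda K}$. By the Paley--Zygmund inequality,
\begin{equation}\label{e:heavy}
\P(U\ge\lambda K\tau_m/10)\ge e^{-C_\lambda K}.
\end{equation}

Let $U_0\le\bT_n$ be the largest centered weight of a path in $\cP_n$ with $\|\gamma\|\le x$. By Proposition \ref{p:reg}, with probability at least $1/2$,
\[
U_0-A_{0,t}(0,z)-A_{n-t,n}(z,0)\le C\tau_n\le CK\tau_m .
\]
This event is independent of $U$, because the two tubes are at distance $1$. Suppose that it occurs together with the event in \eqref{e:heavy}. Then
\[
\bT_n\ge A_{0,t}(0,z)+U+A_{n-t,n}(z,0)-|z|^2/t\ge U_0+(\lambda/10-C)K\tau_m .
\]
For a large constant $\lambda$, this gives $\bT_n>U_0$, that is, $\|\Gamma_n\|>x$.
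\end{proof}

\begin{proof}[Proof of Corollary \ref{c:lim}]
By \eqref{e:sigreg}, the choice $m=\lfloor c\delta^\alpha n\rfloor$ gives $\sigma_m\le\delta\sigma_n$. The choice $m=\lceil C\delta^{4/3}n\rceil$ gives $\sigma_m\ge\delta\sigma_n$, provided that $m\le n$; if $m>n$, the upper bound is trivial. Part (i) now follows from Theorem \ref{t:sb}.

For tightness, apply \eqref{e:out} with $m=n$ to the set of paths whose rescaled interpolation has $\frac13$-H\"older seminorm at most $\lambda$. By \eqref{e:sigma} and the H\"older continuity of the Brownian bridge, the resulting bound tends to $0$ as $\lambda\to\infty$, uniformly in $n$. The estimates for $\pi$ follow from part (i), Theorem \ref{t:one} and the Portmanteau theorem, after adjusting constants.
\end{proof}

\section{Concluding remarks and possible extensions}\label{s:dis}

\subsection{Other norms}
Proposition \ref{p:comp} holds for all closed symmetric convex sets. It therefore turns any Gaussian small ball estimate, for instance in an $L^p$ or H\"older norm, into a lower bound for the geodesic. We have proved a matching upper bound only for the supremum norm.

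\subsection{The exponent}
Lemma \ref{l:anti}, with $U=U'$ constant, and Proposition \ref{p:reg} show that $\tau_n$ has the order of the standard deviation of $T_n$. By \eqref{e:sigma}, Theorems \ref{t:sb} and \ref{t:ld} thus determine both tails of $\|\Gamma_n\|$ from the sequence $\operatorname{Var}T_n$ alone. In particular, for $d=1$ the estimate $\operatorname{Var}T_n\asymp n^{2/3}$ would give exactly the exponent $3/2$ of \cite{BB}. We do not determine the growth of this sequence.

\subsection{Other models}
Proposition \ref{p:lc} uses the quadratic step cost and the log-concavity of the environment. Our proofs therefore do not cover lattice models or Poissonian environments. We expect Theorem \ref{t:sb} to hold for these as well.

\end{document}
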